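\documentclass[11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\Wass}{\mathcal{W}_1}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\ii}{\mathrm{i}}
\DeclareMathOperator{\dv}{div}

\title[Nonlinear nudging and common noise]{Strong Feller property by nonlinear nudging: McKean--Vlasov equations with finite-dimensional common noise}
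\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider McKean--Vlasov diffusions on the $d$-dimensional torus with a real-analytic interaction, a non-degenerate individual noise, and a common noise made of finitely many Brownian motions ($2d^2$ suffice if $d\geq2$, and four if $d=1$). We prove that the conditional law is a strong Feller process on the space of probability measures. We also prove that it has a unique invariant law, which it approaches exponentially fast in total variation, however strong the interaction and however weak the common noise. Propagation of chaos in law, uniformly in time, follows. The proof nudges one solution onto another in finite time, with a gain and a spatial resolution that increase as the error decreases.
\end{abstract}

\maketitle

\section{Introduction}

A large population of weakly interacting diffusions is described by a deterministic nonlinear equation for its distribution. When the interaction is strong, this equation can have several stable equilibria \cite{Dawson,CGPS}. Being deterministic, it also has no smoothing effect on functions of the distribution, which is a basic obstacle in mean field control and games \cite{CD}. In finite dimensions, noise removes both defects. The corresponding remedy for a population is a \emph{common noise}, felt by all particles at once. On the torus $\T^d$ this leads to
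\begin{equation}\label{MV}
dX_t=b[\mu_t](X_t)\,dt+\sqrt{2\nu}\,dB_t+\sum_{i=1}^q\sigma_i(X_t)\circ dW^i_t,
\qquad \mu_t=\mathrm{Law}(X_t\mid W),
\end{equation}
where $B$ and $W$ are independent Brownian motions. The conditional law solves
\begin{equation}\label{FP}
d\mu_t=\big(\nu\Delta\mu_t-\dv(\mu_t\,b[\mu_t])\big)\,dt-\sum_{i=1}^q\dv(\mu_t\sigma_i)\circ dW^i_t
\end{equation}
and is a Markov process on the space $\cP$ of probability measures. We write $P_t$ for its semigroup. Two questions arise. Can a common noise make $P_t$ strong Feller, so that bounded measurable functions on $\cP$ become continuous? Does a weak common noise restore the uniqueness of equilibrium for a general interaction?

To our knowledge, the smoothing estimates available for diffusions on spaces of probability measures require infinitely many Brownian motions and one space dimension; see Marx \cite{Marx} for the circle and Delarue and Hammersley \cite{DH} for the line. Infinite-dimensional noise also restores uniqueness in \cite{Delarue} and \cite{ABKO}; in the latter it is additive and does not preserve positivity. For an additive finite-dimensional common noise, uniqueness of the invariant law has been proved under convexity assumptions or relations between the strengths of the noises and the interaction \cite{Maillet,DTM}. It has also been proved for divergence-free transport noise that is mixing and sufficiently strong \cite{GGM}. We know of no result giving the strong Feller property for \eqref{FP} with $q<\infty$, or uniqueness for a general interaction and an arbitrarily weak noise. The general theory of parabolic equations does not suggest the first property: it is known for noise that is sufficiently non-degenerate and not too smooth \cite{HM18}, and has been expected to fail for finite-dimensional noise \cite{HM08}.

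Our approach comes from data assimilation. The algorithm of Azouani, Olson and Titi \cite{AOT} synchronizes a model with a reference solution through a feedback proportional to the observed error $w$. Following \cite{LP}, Carlson, Larios and Titi \cite{CLT} studied the nonlinear feedback $w\|w\|^{-\gamma}$, $0<\gamma<1$. Its gain diverges as the error vanishes, although its size $\|w\|^{1-\gamma}$ tends to zero. They obtained super-exponential convergence, down to a precision fixed by the resolution of the data. Both features suit our problem. If the feedback is a shift of the common noise, then its small size makes it nearly invisible in total variation, while its large gain can make two solutions meet in finite time.

We answer both questions affirmatively, in every dimension, for every real-analytic pair interaction and for an explicit finite family of fields $\sigma_i$ of arbitrary nonzero amplitude. Theorem \ref{thm_SF} shows that $\mu\mapsto P_t(\mu,\cdot)$ is uniformly continuous from the Wasserstein distance to total variation, for every $t>0$. Theorem \ref{thm_mixing} gives exponential convergence in total variation to a unique invariant law. Corollary \ref{cor_chaos} gives a uniform-in-time mean field limit.

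The precision barrier of \cite{CLT} has to be removed, and we do so by letting the resolution depend on the error as well. On a time window of length $N^{-2}$, diffusion takes care of the frequencies well above $N$. The others must be reached through Lie brackets of the $\sigma_i$, of length roughly $N$. Our main estimate (Theorem \ref{thm_nudge}) shows that, along a typical Brownian path, this requires a gain of only $\exp(CN^{5/4})$. When the error is $\epsilon=2^{-j}$ we take $N=j^{3/4}$. The gain is then below $\epsilon^{-\gamma}$ for any $\gamma>0$ and large $j$, and the window lengths $j^{-3/2}$ are summable.

Several other ingredients are borrowed. Singular drifts were used for coupling by Wang \cite{Wang}. Shrinking windows with growing frequencies go back to Lebeau and Robbiano \cite{LR}; see \cite{Xiang} for a feedback version. The non-adapted least-squares shift of the noise is that of Hairer and Mattingly \cite{HM06}, and finite-rank shifts also appear in \cite{LLL}. Stochastic Taylor expansions are a classical route to H\"ormander's theorem \cite{KS}; the new point here is the dependence on the length of the brackets. Splitting a small smooth variable off the noise is in the spirit of \cite{BC}.

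Section \ref{sec_pre} collects the assumptions and the results we quote. Section \ref{sec_est} treats the nudged system on a short window, and Section \ref{sec_nudge} constructs the nudging term. The main theorems are in Section \ref{sec_conv}, followed by a short conclusion. Two elementary lemmas are proved in the Appendix.

\section{Preliminaries}\label{sec_pre}

The torus $\T^d=(\R/2\pi\mathbb Z)^d$ carries the normalized Lebesgue measure. We write $\|\cdot\|$ for the $L^2$ norm and $L^2_0$ for the functions of mean zero, and we identify densities with measures. The space $\cP$ is compact for the $1$-Wasserstein distance $\Wass$. Total variation distances take values in $[0,1]$. For $R\geq1$, let $\cD_R$ be the set of probability densities with $R^{-1}\leq\rho\leq R$. We assume the following throughout.
\begin{itemize}
\item[(H1)] $\nu>0$, and $b[\mu](x)=\int K(x,y)\,\mu(dy)$ with $K:\T^d\times\T^d\to\R^d$ real analytic.
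\item[(H2)] The fields $\sigma_1,\dots,\sigma_q$ are real trigonometric polynomials. Their span contains $\cos(x_l)e_i$ and $\sin(x_l)e_i$ for $1\leq i,l\leq d$. If $d=1$, it also contains $\cos2x$ and $\sin 2x$.
\end{itemize}
Condition (H2) survives multiplication of the $\sigma_i$ by any nonzero constant. An analytic external force can be absorbed into $K$. So can the It\^o--Stratonovich correction, and hence our results also hold for the It\^o version of \eqref{MV}.

For a deterministic $h\in L^2_{\rm loc}([0,\infty);\R^q)$, the \emph{nudged system} is \eqref{MV} with the additional drift $\sum_ih^i(t)\sigma_i$. Given a diffeomorphism $\psi=\mathrm{id}+\chi$ of $\T^d$ and a vector field $\sigma$, put
\begin{gather*}
\sigma_\chi=(D\psi)^{-1}\sigma\circ\psi,\qquad
K_\chi(x,y)=D\psi(x)^{-1}K(\psi(x),\psi(y)),\\
b_\chi[r]=\int K_\chi(\cdot,y)r(y)\,dy,\qquad
a_\chi=(D\psi^TD\psi)^{-1},\qquad c_\chi=\nu a_\chi\nabla\log\det D\psi,\\
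F_\chi(r)=\dv\big(\nu a_\chi\nabla r-r\,c_\chi-r\,b_\chi[r]\big).
\end{gather*}
The next statement summarizes the standard theory for smooth bounded coefficients.

\begin{theorem}[see \cite{KX,CD,Kunita}]\label{thm_standard}
For each initial law $\mu\in\cP$, the nudged system has a unique strong solution. Almost surely, it is obtained from the solution with $h=0$ by replacing $W$ with $W+\int_0^\cdot h$. For $h=0$ the process $\mu_t$ is Markov, and two solutions driven by the same $W$ satisfy
\begin{equation}\label{Lip}
\E\,\Wass(\mu_t,\mu_t')\leq e^{Ct}\,\Wass(\mu,\mu').
\end{equation}
Let $\psi_t=\mathrm{id}+\chi_t$ be the stochastic flow of diffeomorphisms of $d\psi=\sum_i\sigma_i(\psi)\circ dW^i$. Then the conditional law of the nudged system is $(\psi_t)_\#r(t)$, where
\begin{equation}\label{Lagr}
\partial_tr=F_{\chi_t}(r)-\sum_ih^i\dv\big(r\,(\sigma_i)_{\chi_t}\big),\qquad r(0)=\mu .
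\end{equation}
\end{theorem}

Here \eqref{Lip} comes from It\^o's formula for $|X_t-X'_t|$ and Gr\"onwall's inequality. Equation \eqref{Lagr} is the Fokker--Planck equation of $\psi_t^{-1}(X_t)$, conditionally on $W$.

For $h=0$, we may regard \eqref{Lagr} as a linear parabolic equation in divergence form. Its coefficient bounds and its ellipticity on $[0,T]$ depend only on $\sup_{t\leq T}\|\psi_t^{\pm1}\|_{C^2}$. The two-sided Gaussian bounds and the H\"older estimate for such equations therefore give the following.

\begin{theorem}[see \cite{Aronson}]\label{thm_Aronson}
For $T>0$ there is a finite random variable $R_*\geq1$, independent of the choice of $\mu$, such that almost surely $\mu_t\in\cD_{R_*}$ for all $t\in[T/2,T]$ and $\|\mu_{T/2}\|_{C^{1/R_*}}\leq R_*$.
\end{theorem}

\begin{theorem}[{\cite[Theorem 8]{CW}}]\label{thm_CW}
There is an absolute constant $C_*$ such that every polynomial $p$ of degree at most $m$ in independent standard Gaussian variables satisfies
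\[
\Prob\big(|p|<\eta\,(\E p^2)^{1/2}\big)\leq C_*m\,\eta^{1/m}\qquad\text{for all }\eta>0 .
\]
\end{theorem}

By $L^2$ approximation, the same bound holds on the sum of the Wiener chaoses of order at most $m$.

We will need two elementary lemmas, whose proofs are deferred to the Appendix. Write $[u,v]=u\cdot\nabla v-v\cdot\nabla u$. A \emph{bracket of length} $n\geq0$ is a field $[\sigma_{i_1},[\dots,[\sigma_{i_n},\sigma_{i_0}]\dots]]$.

\begin{lemma}\label{lem_brackets}
There is $C$ with the following property. For $k\in\mathbb Z^d$ and a unit vector $v\in\mathbb C^d$, the field $e^{\ii k\cdot x}v$ is a linear combination of brackets of length at most $d|k|+1$, and the moduli of the coefficients sum to at most $(C(1+|k|))^{d|k|+2}$.
\end{lemma}

Set $W^0_t=t$. For a word $\bi=(i_1,\dots,i_n)$ in the letters $0,\dots,q$, put $|\bi|=n$ and let
\[
I_\bi(t)=\int_{0<s_1<\dots<s_n<t}dW^{i_1}_{s_1}\cdots dW^{i_n}_{s_n}
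\]
be the iterated It\^o integral, with $I_\emptyset=1$.

\begin{lemma}\label{lem_poly}
There is an absolute constant $C$ with the following property. Let $m\geq1$, $0<\delta\leq1$ and $p(t)=\sum_{|\bi|\leq m}c_\bi I_\bi(t)$, with real coefficients $c_\bi$. If a word $\mathbf j$ of length $n\leq m$ does not contain the letter $0$, then for some deterministic $t\in(0,\delta]$,
\[
\Prob\big(|p(t)|\geq(Cm)^{-4m}\delta^{n/2}|c_{\mathbf j}|\big)\geq\tfrac34 .
\]
\end{lemma}

\section{Estimates for the Nudged System}\label{sec_est}

We first place the flow in a space of analytic functions. Fix $\alpha_0\in(0,1]$ such that the Fourier coefficients of $K$ are $O(e^{-3\alpha_0(|k|+|l|)})$. Let $\cA$ be the Banach algebra with norm $\sum_ke^{\alpha_0|k|}|\hat f_k|$; for functions of two variables, the weight is $e^{\alpha_0(|k|+|l|)}$. Let $\cH$ be the Hilbert space of vector fields with
\[
\|\chi\|_\cH^2=\sum_k(1+|k|)^{2d+4}e^{2\alpha_0|k|}|\hat\chi_k|^2<\infty .
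\]
Componentwise multiplication is bounded on $\cH$, and derivatives of order at most two map $\cH$ into $\cA$. Hence $\Sigma_i(\chi)=\sigma_i(\cdot+\chi)$ is an entire map of the complexification of $\cH$.

Expanding in Fourier and Neumann series, we can fix $\theta>0$ with the following properties. On the complex ball $\|\chi\|_\cH<3\theta$, the coefficients $a_\chi,c_\chi,K_\chi,(\sigma_i)_\chi$ are bounded holomorphic functions with values in $\cA$, and $\|a_\chi-\mathrm{Id}\|_\cA\leq\frac12$. For real $\chi$ in this ball, $\psi$ is a diffeomorphism with $\frac12\leq\det D\psi\leq2$, and each $C^m$ norm of $\psi$ and $\psi^{-1}$ is uniformly bounded.

The equation $d\chi=\sum_i\Sigma_i(\chi)\circ dW^i$, $\chi_0=0$, can be solved in $\cH$ until $\|\chi\|_\cH$ reaches $\theta$. Evaluation at points shows that its solution is the flow of Theorem \ref{thm_standard}. For a window length $\tau\leq1$, let $\Omega_0$ be the event that $\|\chi_t\|_\cH<\theta$ on $[0,\tau]$. Doob's inequality gives
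\begin{equation}\label{Omega0}
\Prob(\Omega_0^c)\leq C\tau .
\end{equation}

\emph{For the rest of this section and in the next, $R$ is fixed, $\rho\in\cD_R$, $\tau$ is sufficiently small depending on $R$, and $N=\tau^{-1/2}$.} Constants may depend on $R$ and on the data in (H1) and (H2), but not on $\tau$ or $\rho$.

Let $r$ solve \eqref{Lagr} with $h=0$ and $r(0)=\rho$. The linearization of $F_\chi$ at $r$, acting on $L^2_0$, and its adjoint are
\begin{align*}
\cL_{\chi,r}\xi&=\dv\big(\nu a_\chi\nabla\xi-\xi(c_\chi+b_\chi[r])-r\,b_\chi[\xi]\big),\\
\cL_{\chi,r}^*\phi&=\dv(\nu a_\chi\nabla\phi)+(c_\chi+b_\chi[r])\cdot\nabla\phi+\int r(y)\nabla\phi(y)\cdot K_\chi(y,\cdot)\,dy-\text{(mean)}.
\end{align*}
Let $J_{s,t}$ be the propagator of $\cL_{\chi_t,r(t)}$ and put $J=J_{0,\tau}$. For $\phi_\tau\in L^2_0$, the function $\phi(t)=J_{t,\tau}^*\phi_\tau$ solves $\partial_t\phi=-\cL^*_{\chi_t,r(t)}\phi$. Following \cite{FT}, we use the norms $\|u\|_\alpha=\|e^{\alpha|\nabla|}u\|$.

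\begin{theorem}\label{thm_est}
There are $C_1\geq1$ and $c,C>0$ such that the following hold on $\Omega_0$.
\begin{itemize}
\item[(a)] For $0\leq s\leq t\leq\tau$ we have $r(t)\geq1/(2R)$ and $\|J_{s,t}\|\leq2$, and
\[
\|r(t)\|_{Nt}\leq C_1,\qquad\|\phi(t)\|_{N(\tau-t)}\leq C_1\|\phi_\tau\| .
\]
\item[(b)] Let $\xi\in L^2_0$ and $h\in L^2(0,\tau;\R^q)$ satisfy $\|\xi\|+\|h\|\leq c$. Then \eqref{Lagr} with datum $\rho+\xi$ has a unique solution in $C([0,\tau];L^2)\cap L^2(0,\tau;H^1)$. Its final value $\Psi(\xi,h)$ is differentiable, and
\[
\|D\Psi(\xi,h)-D\Psi(0,0)\|\leq C(\|\xi\|+\|h\|).
\]
Moreover $D\Psi(0,0)(\xi,h)=J\xi+Sh$, where
\[
Sh=-\sum_i\int_0^\tau h^i(t)\,J_{t,\tau}\dv\big(r(t)(\sigma_i)_{\chi_t}\big)\,dt .
\]
\end{itemize}
\end{theorem}

\begin{proof}
Since $r$ is a probability density, $|\dv(c_\chi+b_\chi[r])|\leq C$. The maximum principle gives $r\geq e^{-Ct}/R\geq1/(2R)$.

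For $0\leq\alpha\leq\alpha_0$ we have $\|fu\|_\alpha\leq\|f\|_\cA\|u\|_\alpha$, and also $\|b_\chi[u]\|_\cA\leq C\|u\|_{L^1}$. Taking $u=r$ and $\alpha=Nt\leq\sqrt\tau$, we obtain
\[
\frac12\frac d{dt}\|u\|_\alpha^2+\frac\nu2\|\nabla u\|_\alpha^2\leq(N+C)\|u\|_\alpha\|\nabla u\|_\alpha .
\]
The computation is justified by truncating the weight to $e^{\alpha\min(|k|,n)}$. Thus $\frac d{dt}\|u\|_\alpha^2\leq CN^2\|u\|_\alpha^2$, which gives the bound on $r$ because $N^2\tau=1$. The same inequality holds for $u=\phi$ in reversed time, since the integral term of $\cL^*\phi$ has $\cA$ norm at most $C\|r\|\|\nabla\phi\|$.

Without weights, the same estimate shows that a solution of $\partial_t\zeta=\cL_{\chi_t,r(t)}\zeta+f$ on $[s,\tau]$ satisfies
\begin{equation}\label{linear}
\sup_{s\leq t\leq\tau}\|\zeta(t)\|\leq2\|\zeta(s)\|+C\|f\|_{L^2H^{-1}} .
\end{equation}
This completes (a). For (b), write the solution as $r+\zeta$. Then $\zeta(0)=\xi$, and $\zeta$ solves the linear equation with
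\[
f=-\sum_ih^i\dv\big((r+\zeta)(\sigma_i)_\chi\big)-\dv(\zeta\,b_\chi[\zeta]).
\]
This is a sum of bounded linear and bilinear maps of $(\zeta,h)\in C([0,\tau];L^2)\times L^2$, with values in $L^2H^{-1}$. By \eqref{linear} and the contraction principle, $\zeta$ is a bounded analytic function of $(\xi,h)$ on a complex ball of fixed radius. Cauchy's estimate gives the bound on $D\Psi$, and Gr\"onwall's inequality gives uniqueness.
\end{proof}

\section{Construction of the Nudging Term}\label{sec_nudge}

Set $\kappa=\exp(-N^{5/4})$. Divide $[\tau/2,3\tau/4]$ into equal cells of length $\ell\in[\kappa^8/2,\kappa^8]$. Let $\cU\subset L^2(0,\tau;\R^q)$ consist of the functions that are constant on each cell and vanish outside the cells. Then $\dim\cU\leq\kappa^{-9}$. From now on $S$ denotes the restriction $S:\cU\to L^2_0$. On $\Omega_0$ we define the nudging operator
\[
\cN=-S^*\big(SS^*+\kappa^{12}/400\big)^{-1}J:\ L^2_0\to\cU .
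\]

\begin{theorem}\label{thm_nudge}
Let $\Omega_1$ be the subset of $\Omega_0$ on which
\begin{equation}\label{nudge}
\|\cN\xi\|\leq2\kappa^{-6}\|\xi\|,\qquad\|J\xi+S\cN\xi\|\leq\tfrac1{10}\|\xi\|\qquad\text{for all }\xi\in L^2_0 .
\end{equation}
Then $\Prob(\Omega_1^c)\leq C\tau$.
\end{theorem}

We argue by duality. For a vector field $\sigma$, let
\[
g_\sigma(\chi,r,\phi)=\int r\,\sigma_\chi\cdot\nabla\phi\,dx,
\]
and write $g_i=g_{\sigma_i}$. Then $S^*\phi_\tau$ is the orthogonal projection onto $\cU$ of the function
\[
O(t)=\big(g_i(\chi_t,r(t),\phi(t))\big)_{i=1}^q .
\]
We need a lower bound for $O$ that holds for all $\phi_\tau$ at once. Since $\phi$ is not adapted, we will compare it with finitely many adapted Galerkin solutions.

Call a pair $(r,\phi)\in L^2\times L^2_0$ \emph{regular} if
\[
r\geq\frac1{2R},\qquad\|\phi\|\geq\frac1{40},\qquad\|r\|_{1/(4N)}\leq C_1,\qquad\|\phi\|_{1/(4N)}\leq C_1 .
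\]
Let $\Pi$ be the projection onto frequencies $|k|\leq N^3$. Call $z=(\chi,\hat r,\hat\phi)\in\cH\times\Pi L^2\times\Pi L^2_0$ \emph{admissible} if $\|\chi\|_\cH\leq\theta$ and $(\hat r,\hat\phi)$ lies within $L^2$ distance $N^{-d-5}$ of the set of regular pairs. Put $n_0=\lceil dN^{6/5}\rceil+1$.

\begin{lemma}\label{lem_nondeg}
For every admissible $z$ there is a bracket $\sigma$ of length at most $n_0$ such that $|g_\sigma(z)|\geq N^{-Cn_0}$.
\end{lemma}

\begin{proof}
Let $(r,\phi)$ be a regular pair within distance $2N^{-d-5}$ of $(\hat r,\hat\phi)$. Put $f=\phi\circ\psi^{-1}$ and $\varrho=\psi_\#r\geq1/(4R)$. Then
\[
g_v(\chi,r,\phi)=\int\varrho\,v\cdot\nabla f\qquad\text{for every field }v .
\]
We have $\|\nabla f\|\geq c\|\nabla\phi\|\geq c/40$, and $\|f\|_{H^m}\leq C_m\|\phi\|_{H^m}\leq C_mN^m$ for every $m$. Let $v$ be the Fourier truncation of $\nabla f$ to $|k|\leq N^{6/5}$. Then
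\[
\|\nabla f\|_\infty+\sum_k|\hat v_k|\leq CN^{d+1},\qquad
\|\nabla f-v\|_\infty\leq C_mN^{m-\frac65(m-d-1)}\leq CN^{-d-2},
\]
if $m$ is fixed large enough. Consequently
\[
g_v(\chi,r,\phi)\geq\frac{\|\nabla f\|^2}{4R}-\frac CN\geq c'>0 .
\]
Next, $\|\nabla\phi\|\leq CN$ and $\|\nabla(\phi-\hat\phi)\|\leq N^3\|\phi-\hat\phi\|+\|\nabla(1-\Pi)\phi\|\leq CN^{-d-2}$. So replacing $(r,\phi)$ by $(\hat r,\hat\phi)$ changes $g_v$ by at most $C/N$, and $g_v(z)\geq c'/2$. By Lemma \ref{lem_brackets}, $v$ is a combination of brackets of length at most $n_0$, with coefficients of total modulus at most $N^{Cn_0}$. As $g_v$ is linear in $v$, the claim follows.
\end{proof}

Consider the autonomous equation for $Z=(\chi,\hat r,\hat\phi)$ given by
\begin{equation}\label{Galerkin}
d\chi=\sum_i\Sigma_i(\chi)\circ dW^i,\qquad
\partial_t\hat r=\Pi F_\chi(\hat r),\qquad
\partial_t\hat\phi=-\Pi\cL^*_{\chi,\hat r}\hat\phi .
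\end{equation}
Let $\cB$ be the real set $\{\|\chi\|_\cH\leq\theta,\ \|\hat r\|\leq3C_1,\ \|\hat\phi\|\leq3C_1\}$. On the complex $\theta$-neighborhood of $\cB$, the vector fields in \eqref{Galerkin} and the functions $g_i$ are holomorphic and bounded by $CN^6$.

\begin{lemma}\label{lem_trial}
There is a constant $A\geq4d+16$ such that the following holds with $\delta=N^{-A}$. If $Z$ starts from an admissible point $z$, then
\[
\Prob\Big(Z_t\in\cB\text{ and }\max_i|g_i(Z_t)|\leq2\kappa\text{ for all }t\in[0,\delta]\Big)\leq\frac12 .
\]
\end{lemma}

\begin{proof}
For $1\leq i\leq q$, let $L^i$ be differentiation along $(\Sigma_i,0,0)$. Let $L^0$ be the generator of \eqref{Galerkin}, that is, differentiation along the drift plus $\frac12\sum_{i\geq1}(L^i)^2$. Write $L^\bi=L^{i_1}\cdots L^{i_n}$. Differentiating $(D\psi)^{-1}\sigma\circ\psi$ in the direction $\sigma_i\circ\psi$ gives
\[
L^ig_\sigma=g_{[\sigma_i,\sigma]},\qquad 1\leq i\leq q .
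\]
By Lemma \ref{lem_nondeg}, there are therefore a function $g=g_{i_0}$ and a word $\mathbf j$ without the letter $0$ such that $|\mathbf j|\leq n_0$ and $|L^{\mathbf j}g(z)|\geq N^{-Cn_0}$.

Take $m=2n_0$. Apply Cauchy's estimate repeatedly, reducing the radius of the neighborhood by $\theta/(4m+4)$ for each first-order derivative. This gives
\[
\sup_\cB|L^\bi g|\leq(CmN^6)^{2|\bi|+1}\qquad\text{for }|\bi|\leq m+1 .
\]
Up to the exit time from $\cB$, iteration of It\^o's formula yields
\[
g(Z_t)=p(t)+\mathcal R(t),\qquad p(t)=\sum_{|\bi|\leq m}L^\bi g(z)\,I_\bi(t).
\]
Here $\mathcal R$ is a sum of $(q+1)^{m+1}$ iterated integrals of order $m+1$. Their innermost integrands are the processes $L^\bi g(Z)$ with $|\bi|=m+1$, stopped at the exit time. With this definition $p$ and $\mathcal R$ make sense for all $t\leq\delta$, and each integration gains a factor $\sqrt\delta$ in $L^2(\Prob)$.

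Using Lemma \ref{lem_poly}, we find a constant $C_2$, independent of $A$, and a deterministic $t\leq\delta$ such that
\[
\big(\E\,\mathcal R(t)^2\big)^{1/2}\leq\delta^{n_0}N^{C_2n_0},\qquad
\Prob(|p(t)|\geq\lambda)\geq\tfrac34,\qquad\text{where }\lambda=\delta^{n_0/2}N^{-C_2n_0}.
\]
Choose $A=\max(4C_2+2,\,4d+16)$. Then the first bound is at most $N^{-n_0}\lambda\leq\lambda/4$, so $\Prob(|\mathcal R(t)|>\lambda/2)\leq\frac14$. Finally, $\log(1/\lambda)\leq CN^{6/5}\log N$, so $\lambda>4\kappa$ for large $N$. On the event in the statement we must therefore have $|p(t)|<\lambda$ or $|\mathcal R(t)|>\lambda/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_nudge}]
\emph{Step 1: repeated trials.} Put $t_0=\tau/2$, $M=\lceil N^{3d+3}\rceil$ and $t_1=t_0+M\delta\leq3\tau/4$. Since $A\geq4d+16$,
\begin{equation}\label{short}
N^6(t_1-t_0)\leq2N^{-d-7}.
\end{equation}
Let $\mathcal V$ be an $e^{-N^2}$-net of the ball of radius $C_1$ in $\Pi L^2_0$, with $|\mathcal V|\leq\exp(CN^{3d+2})$. For $v\in\mathcal V$, let $Z^v$ solve \eqref{Galerkin} from time $t_0$, with initial value $(\chi_{t_0},\Pi r(t_0),v)$. This process is adapted.

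Let $\mathcal E_v$ be the event that $Z^v_t$ is defined and admissible, and $\max_i|g_i(Z^v_t)|\leq2\kappa$, for all $t\in[t_0,t_1]$. Admissible points belong to $\cB$. Applying Lemma \ref{lem_trial} and the Markov property on $M$ consecutive intervals of length $\delta$, we get $\Prob(\mathcal E_v)\leq2^{-M}$. Hence
\[
\Prob\Big(\bigcup_{v\in\mathcal V}\mathcal E_v\Big)\leq2^{-M}\exp(CN^{3d+2})\leq\tau .
\]
By the Burkholder--Davis--Gundy inequality with exponent $8$, the probability that $\Omega_0$ occurs and $\chi$ oscillates by more than $\ell^{1/4}$ in $\cH$ on some cell is at most $\ell^{-1}\cdot C\ell^4/\ell^2=C\ell$. Let $\Omega_2$ be $\Omega_0$ with this event and all the $\mathcal E_v$ removed. By \eqref{Omega0}, $\Prob(\Omega_2^c)\leq C\tau$. The rest of the proof is pathwise, on $\Omega_2$.

\emph{Step 2: a lower bound for $O$.} Suppose that $\|\phi_\tau\|=1$ and $\|\phi(t_0)\|\geq1/40$. By Theorem \ref{thm_est}(a), the pair $(r(t_0),\phi(t_0))$ is regular, and
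\begin{equation}\label{analytic}
\|r(t)\|_{1/(4N)}\leq C_1,\qquad\|\phi(t)\|_{1/(4N)}\leq C_1\qquad\text{for }t\in[\tau/2,3\tau/4].
\end{equation}
Choose $v\in\mathcal V$ within $e^{-N^2}$ of $\Pi\phi(t_0)$. By \eqref{short}, the last two components of $Z^v$ move by at most $CN^{-d-7}$ on $[t_0,t_1]$. So $Z^v$ remains admissible there.

By \eqref{analytic}, $(1-\Pi)r$ and $(1-\Pi)\phi$ are $O(N^6e^{-N^2/4})$ in $H^2$. Thus $(\Pi r,\Pi\phi)$ satisfies the last two equations of \eqref{Galerkin} up to an error of at most $e^{-N^2/5}$. These equations have Lipschitz constant $CN^6$. Gr\"onwall's inequality and \eqref{short} now give
\[
|O_i(t)-g_i(Z^v_t)|\leq e^{-N^2/6}\leq\kappa\qquad\text{on }[t_0,t_1].
\]
Since $\mathcal E_v$ does not occur, $|O_i(t)|\geq\kappa$ for some $i$ and some $t\in[t_0,t_1]$.

Again by \eqref{analytic}, $\|\partial_tr\|+\|\nabla\phi\|\leq CN^2$ and $\|\partial_t\nabla\phi\|\leq CN^3$. The oscillation of $O_i$ on a cell is therefore at most $CN^4\ell^{1/4}\leq\kappa/2$. It follows that
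\[
\|S^*\phi_\tau\|\geq\tfrac12\kappa\sqrt\ell\geq\tfrac13\kappa^5 .
\]

\emph{Step 3: duality.} Let $\|\phi_\tau\|=1$. If $\|\phi(t_0)\|<1/40$, then $\|J^*\phi_\tau\|\leq1/20$. Otherwise, Step 2 gives $\|J^*\phi_\tau\|\leq2\leq\kappa^{-6}\|S^*\phi_\tau\|$. By homogeneity,
\[
\|J^*\phi_\tau\|\leq\tfrac1{20}\|\phi_\tau\|+\kappa^{-6}\|S^*\phi_\tau\|\qquad\text{for all }\phi_\tau\in L^2_0 .
\]
The right-hand side is the support function of the closed convex set
\[
\{e-Sh:\ \|e\|\leq1/20,\ \|h\|\leq\kappa^{-6}\}.
\]
By the Hahn--Banach theorem, this set contains $J\xi$ whenever $\|\xi\|=1$. For such $\xi$, the minimum over $h\in\cU$ of
\[
\|J\xi+Sh\|^2+\frac{\kappa^{12}}{400}\|h\|^2
\]
is therefore at most $2/400$. The minimizer is $\cN\xi$, so \eqref{nudge} holds. Thus $\Omega_2\subset\Omega_1$.
\end{proof}

\section{Convergence}\label{sec_conv}

We now tie the window, and with it the resolution and the gain, to the size of the error. When the error is at most $\epsilon=2^{-j}$, we use
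\[
\tau_j=j^{-3/2},\qquad N=j^{3/4},\qquad\kappa=\exp(-j^{15/16}).
\]
For each $\gamma>0$ and all large $j$, the nudging term in \eqref{nudge} then has norm at most $\epsilon^{1-\gamma}$. It depends on the noise over the whole window, so Girsanov's theorem does not apply to it. We handle this by holding back a small independent Gaussian part of the noise and shifting only that part.

\begin{lemma}\label{lem_step}
For every $R$ there are $j_0$ and $C_R$ with the following property. Let $j\geq j_0$ and $\rho\in\cD_R$, and let $\rho'$ be a probability density with $\|\rho-\rho'\|\leq2^{-j}$. Then $P_{\tau_j}(\rho,\cdot)$ and $P_{\tau_j}(\rho',\cdot)$ have a coupling $(\rho_+,\rho_+')$, measurable in $(\rho,\rho')$, such that
\[
\Prob\big(\|\rho_+-\rho'_+\|>2^{-j-1}\big)\leq C_R\,\tau_j .
\]
\end{lemma}

\begin{proof}
Write $\tau=\tau_j$, $\epsilon=2^{-j}$ and $\xi=\rho'-\rho$. For large $j$ we have $\epsilon\leq\kappa^{20}$ and $\kappa\leq\tau$. Put $s=\kappa^{12}$.

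Let $\widetilde W$ be obtained from a Brownian motion on $[0,\tau]$ by multiplying the $\cU$-component of its white noise by $\sqrt{1-s^2}$. The law of $\widetilde W$ has a density with respect to Wiener measure that is at most $(1-s^2)^{-\dim\cU/2}\leq2$. If $\eta$ is independent of $\widetilde W$ and has the Gaussian law $\mathsf N(0,s^2\mathrm{Id})$ on $\cU$, then $\widetilde W+\int_0^\cdot\eta$ is a Brownian motion.

Construct $\psi$, $\Psi$, $\cN$ and $\Omega_1$ from the path $\widetilde W$. By Theorem \ref{thm_nudge} and the bound on the density, $\Omega_1$ fails with probability at most $2C\tau$. Set $h=\cN\xi$ on $\Omega_1$ and $h=0$ elsewhere. Conditionally on $\widetilde W$, the vector $h$ is constant, and $\mathsf N(h,s^2\mathrm{Id})$ is within total variation distance $\|h\|/s$ of $\mathsf N(0,s^2\mathrm{Id})$. Maximal coupling gives $\eta$ and $\eta'$, each with conditional law $\mathsf N(0,s^2\mathrm{Id})$, such that
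\[
\Prob(\eta'\neq\eta+h)\leq2\kappa^{-18}\epsilon\leq2\kappa^2 .
\]
Also $\Prob(\|\eta\|>\kappa^7)\leq\kappa^{-14}s^2\dim\cU\leq\kappa$.

Let $\rho_+$ be the solution at time $\tau$ with datum $\rho$ and noise $\widetilde W+\int_0^\cdot\eta$. Let $\rho'_+$ be the solution with datum $\rho'$ and noise $\widetilde W+\int_0^\cdot\eta'$. These have the required laws, and each step of the construction is measurable in $(\rho,\rho')$.

Both $(\widetilde W,\eta)$ and $(\widetilde W,\eta')$ have a product law. By Fubini's theorem we may therefore apply Theorem \ref{thm_standard} with the shifts $\eta$ and $\eta'$. Almost surely on the event $\Omega_1\cap\{\eta'=\eta+h,\ \|\eta\|\leq\kappa^7\}$, it gives
\[
\rho'_+-\rho_+=(\psi_\tau)_\#\big(\Psi(\xi,\eta+h)-\Psi(0,\eta)\big).
\]
Theorem \ref{thm_est}(b) and \eqref{nudge} yield
\begin{align*}
\|\Psi(\xi,\eta+h)-\Psi(0,\eta)\|
&\leq\|J\xi+Sh\|+C(\|\eta\|+\|h\|+\|\xi\|)(\|h\|+\|\xi\|)\\
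&\leq\frac\epsilon{10}+C(\kappa^7+3\kappa^{-6}\epsilon)\,3\kappa^{-6}\epsilon\leq\frac\epsilon5 .
\end{align*}
The push-forward by $\psi_\tau$ increases $L^2$ norms by a factor of at most $\sqrt2$, which finishes the proof.
\end{proof}

\begin{theorem}\label{thm_SF}
Assume \textup{(H1)} and \textup{(H2)}. For every $T>0$,
\[
\lim_{\epsilon\to0}\ \sup_{\Wass(\mu,\mu')\leq\epsilon}\|P_T(\mu,\cdot)-P_T(\mu',\cdot)\|_{\TV}=0 .
\]
In particular, $P_Tf$ is continuous on $\cP$ for every bounded Borel function $f$.
\end{theorem}

\begin{proof}
Fix $\beta>0$. Choose $R$ with $\Prob(R_*>R)\leq\beta$, where $R_*$ is given by Theorem \ref{thm_Aronson}. Then choose $j_1\geq j_0$ such that
\[
\sum_{j\geq j_1}\tau_j\leq T/2,\qquad C_R\sum_{j\geq j_1}\tau_j\leq\beta .
\]
Put $T_{j_1}=T/2$ and $T_{j+1}=T_j+\tau_j$.

Drive the two solutions by the same noise up to time $T/2$. The densities with $C^{1/R}$ norm at most $R$ form a compact subset of $L^2$, on which $\Wass$ and the $L^2$ distance are uniformly equivalent. By \eqref{Lip}, there is thus $\epsilon>0$ such that $\Wass(\mu,\mu')\leq\epsilon$ implies
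\[
\Prob\big(\|\mu_{T/2}-\mu'_{T/2}\|>2^{-j_1}\big)\leq2\beta .
\]

For $j\geq j_1$, pass from time $T_j$ to time $T_{j+1}$ using the coupling of Lemma \ref{lem_step} if its hypotheses hold, and using the same noise otherwise. Each component has the law of the original process sampled at the times $T_j$. In particular, with probability at least $1-\beta$ the first component lies in $\cD_R$ at all these times. Adding the failure probabilities, we obtain
\begin{equation}\label{meet}
\Prob\big(\|\mu_{T_j}-\mu'_{T_j}\|\leq2^{-j}\text{ for all }j\geq j_1\big)\geq1-4\beta .
\end{equation}
Let $f:\cP\to[0,1]$ be Lipschitz. By \eqref{meet}, by \eqref{Lip} on $[T_j,T]$, and because $\Wass\leq C\|\cdot\|$ on densities,
\[
|P_Tf(\mu)-P_Tf(\mu')|\leq4\beta+Ce^{CT}\,\mathrm{Lip}(f)\,2^{-j}.
\]
Let $j\to\infty$. The total variation distance is the supremum of the left-hand side over such $f$, so it is at most $4\beta$.
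\end{proof}

\begin{remark}
The times $T_j$ increase to a limit $T_\infty$, with $T_\infty-T_j\sim2j^{-1/2}$. On the event in \eqref{meet}, the error at time $T_j$ is therefore at most $\exp(-c(T_\infty-T_j)^{-2})$. In \cite{CLT} the resolution is fixed by the data, and the proof of super-exponential convergence stops at a positive error. Here the resolution can follow the error all the way to zero.
\end{remark}

\begin{theorem}\label{thm_mixing}
Assume \textup{(H1)} and \textup{(H2)}. Then \eqref{FP} has a unique invariant law $\mathfrak m$ on $\cP$. There are $C,c>0$ such that
\[
\sup_{\mu\in\cP}\|P_t(\mu,\cdot)-\mathfrak m\|_{\TV}\leq Ce^{-ct}\qquad\text{for all }t\geq0 .
\]
\end{theorem}

\begin{proof}
By Theorem \ref{thm_SF}, there is a ball $U$ in $(\cP,\Wass)$, centered at the Dirac mass $\delta_0$, such that $\|P_1(\mu,\cdot)-P_1(\mu',\cdot)\|_\TV\leq\frac12$ for all $\mu,\mu'\in U$. We show that $U$ is reached from everywhere with probability bounded below.

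For $L\geq4\nu$, use (H2) to choose a constant $h$ with $\sum_ih^i\sigma_i=-L\sum_l\sin(x_l)e_l$. Consider the nudged system with this $h$. Let $x$ be one coordinate of $X_t$ and put $u=1-\cos x\in[0,2]$. By It\^o's formula, the drift of $u^2$ is
\[
2u\sin x\,(-L\sin x+\beta)+2\alpha u(3-2u)\leq-Lu^2(2-u)+2\alpha u(3-2u)+C/L,
\]
where $|\beta|\leq C$ and $\nu\leq\alpha\leq C$, with $C$ independent of $L$. For $u\geq7/4$, the right-hand side is at most $-\nu u+C/L$. For $u\leq7/4$, it is at most $-Lu^2/8+C/L$, with a larger $C$. In both cases it is at most $-\nu u^2/2+C/L$. Hence
\[
\E u_T^2\leq4e^{-\nu T/2}+C/L .
\]
Since $\E\,\Wass(\mu_T,\delta_0)=\E\operatorname{dist}(X_T,0)$, we can fix $T$ and $L$ so that the nudged solution lies in $U$ at time $T$ with probability at least $\frac12$, for every initial law. The Cameron--Martin formula and the Cauchy--Schwarz inequality then give
\[
P_T(\mu,U)\geq p:=\tfrac14e^{-|h|^2T}\qquad\text{for all }\mu\in\cP .
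\]
Running two solutions independently up to time $T$, we conclude that
\[
\sup_{\mu,\mu'}\|P_{T+1}(\mu,\cdot)-P_{T+1}(\mu',\cdot)\|_\TV\leq1-p^2/2 .
\]
So $P_{T+1}$ is a strict contraction in total variation on the laws on $\cP$. Its unique fixed point is invariant under every $P_t$, because the operators commute. The estimate follows by iteration.
\end{proof}

Now consider $n$ particles with independent individual noises and the same common noise:
\[
dX^l=b[\mu^n_t](X^l)\,dt+\sqrt{2\nu}\,dB^l+\sum_i\sigma_i(X^l)\circ dW^i,\qquad\mu^n_t=\frac1n\sum_{l=1}^n\delta_{X^l_t}.
\]

\begin{corollary}\label{cor_chaos}
Assume \textup{(H1)} and \textup{(H2)}. There are $C,\beta>0$ such that, for every $n$, every deterministic initial configuration and every $1$-Lipschitz function $f$ on $(\cP,\Wass)$,
\[
\sup_{t\geq0}\big|\E f(\mu^n_t)-P_tf(\mu^n_0)\big|\leq Cn^{-\beta}.
\]
\end{corollary}

\begin{proof}
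We start with the usual finite-time estimate. Let $\mu_t$ solve \eqref{FP} from $\mu_0^n$. Let $\bar X^l$ solve the equation of $X^l$, from the same point, with $b[\mu_t]$ in place of $b[\mu^n_t]$. Given $W$, the $\bar X^l_t$ are independent, and the average of their laws is $\mu_t$. Counting particles in cubes of side $\lambda$ shows that their empirical measure is at expected distance at most $C\lambda+C(n\lambda^d)^{-1/2}$ from $\mu_t$. Take $\lambda\approx n^{-1/(d+2)}$ and apply Gr\"onwall's inequality to $\frac1n\sum_l\E|X^l-\bar X^l|$. This gives
\[
\E\,\Wass(\mu^n_t,\mu_t)\leq Ce^{Ct}n^{-1/(d+2)}.
\]
For $t\leq T$ we use this bound directly. For $t>T$ we apply it on $[t-T,t]$, conditionally on the past. By Theorem \ref{thm_mixing}, both $P_Tf$ and $P_tf$ are uniformly within $Ce^{-cT}$ of $\int f\,d\mathfrak m$. The supremum in the statement is thus at most $Ce^{CT}n^{-1/(d+2)}+Ce^{-cT}$. Choose $T$ to be a small multiple of $\log n$.
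\end{proof}

\begin{remark}
The individual noise cannot be omitted from Theorem \ref{thm_SF}. If $\nu=0$, then $\mu_t$ is the image of $\mu$ under a diffeomorphism. The finitely supported measures and the atomless measures then form two disjoint invariant dense sets. Some condition on the $\sigma_i$ is needed too: if they are constant and $K=0$, then the moduli of the Fourier coefficients of $\mu_t$ are deterministic.
\end{remark}

\section{Conclusion}

Finitely many common Brownian motions, of any nonzero amplitude, make the conditional law of a McKean--Vlasov diffusion strong Feller and uniformly ergodic in every dimension. This includes models that have several stationary states in the absence of common noise, such as the supercritical noisy Kuramoto model. The mechanism is a nudging term whose gain grows more slowly than any negative power of the error, and still synchronizes two solutions in finite time.

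The results have limits. Analyticity of the interaction is used to make the Galerkin error smaller than $\kappa$, and we do not treat merely smooth kernels. We obtain no explicit modulus of continuity in Theorem \ref{thm_SF} and no explicit rate in Theorem \ref{thm_mixing}. In particular, we have no short-time gradient estimate like that of \cite{DH}, and we make no claim about uniqueness of equilibria in mean field games.

\section{Appendix}

\subsection{Proof of Lemma \ref{lem_brackets}}
Let $j$ be one of the vectors $\pm e_l$, and let $k\in\mathbb Z^d\setminus\{0,j\}$. Then $|k|^2-k\cdot j\geq1$. A direct computation gives
\[
\big[e^{\ii j\cdot x}k,\ e^{\ii k\cdot x}v\big]=\ii\,e^{\ii(k+j)\cdot x}\big(|k|^2v-(v\cdot j)k\big).
\]
For a given $w\in\mathbb C^d$, the equation $|k|^2v-(v\cdot j)k=w$ is solved by
\[
v=\frac1{|k|^2}\Big(w+\frac{w\cdot j}{|k|^2-k\cdot j}\,k\Big),\qquad|v|\leq2|w| .
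\]
By (H2), $e^{\ii j\cdot x}k$ is a combination of the $\sigma_i$ with coefficients $O(|k|)$. So the conclusion passes from frequency $k$ to frequency $k+j$, at the price of one more bracket and a factor $C|k|$.

It remains to reach each frequency by such steps, starting from those supplied by (H2). If $d=1$, move outward from $\pm2$. If $d\geq2$ and $k$ has two nonzero coordinates $l$ and $l'$, start from $\pm e_l$, step in the direction $\pm e_{l'}$, and then move monotonically to $k$. If $d\geq2$ and $k$ is a nonzero multiple of $e_l$, first reach $k+e_{l'}$ with $l'\neq l$, and then step back. Frequency $0$ is reached from $e_1$ by the step $-e_1$. Each of these paths has at most $d|k|+1$ steps and stays in the ball of radius $|k|+1$. \qed

\subsection{Proof of Lemma \ref{lem_poly}}
Write $\mathbf j=(j_1,\dots,j_n)$. Carry out the $dt$ integrations in $p(t)$, and collect the words that reduce to $\mathbf j$ when their zeros are deleted. Their sum is
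\[
\int_{0<s_1<\dots<s_n<t}f(s_1,s_2-s_1,\dots,t-s_n)\,dW^{j_1}_{s_1}\cdots dW^{j_n}_{s_n},
\]
where $f$ is a polynomial of degree at most $m$ in $n+1$ variables and $f(0)=c_{\mathbf j}$. The remaining terms of $p(t)$ are orthogonal to this one.

Expansion in Legendre polynomials shows that a polynomial $Q$ of degree at most $m$ in one variable satisfies $Q(0)^2\leq(m+1)^2\lambda^{-1}\int_0^\lambda Q^2$ for every $\lambda>0$. Apply this in each variable with $\lambda=\delta/(m+1)$. By It\^o's isometry,
\[
\int_0^\delta\E\,p(t)^2\,dt\geq\int_{[0,\lambda]^{n+1}}f^2\geq\Big(\frac\delta{(m+1)^3}\Big)^{n+1}c_{\mathbf j}^2 .
\]
Hence $(\E\,p(t)^2)^{1/2}\geq(2m)^{-3m}\delta^{n/2}|c_{\mathbf j}|$ for some $t\in(0,\delta]$. The variable $p(t)$ lies in the sum of the chaoses of order at most $m$. Theorem \ref{thm_CW} with $\eta=(4C_*m)^{-m}$ completes the proof. \qed

\end{document}
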